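\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem*{Rmk}{Remark}
\newtheorem*{Rmks}{Remarks}
\newenvironment{enui}{\begin{enumerate}[(i)]}{\end{enumerate}}

\newcommand\om{\omega}
\newcommand\Om{\Omega}
\newcommand\sub{\subseteq}
\newcommand\x{\times}
\newcommand\wo{\setminus}
\newcommand\eps{\varepsilon}
\renewcommand\phi{\varphi}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\UU{\mathcal{U}}
\newcommand\OO{\mathrm{O}}
\newcommand\wt[1]{\widetilde{#1}}
\newcommand\dd{\partial}
\newcommand\id{\operatorname{id}}
\newcommand\Fix{\operatorname{Fix}}
\newcommand\Ham{\operatorname{Ham}}
\newcommand\cl{\operatorname{cl}}
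\newcommand\hol{\operatorname{hol}}
\newcommand\pr{\operatorname{pr}}
\newcommand\Sp{\operatorname{Sp}}
\newcommand\red{{\mathrm{red}}}

\title[Leafwise fixed points and periods of tori]{Leafwise fixed points for $C^0$-small Hamiltonian diffeomorphisms and periods of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Ziltener, a Hamiltonian flow that stays $C^0$-close to the inclusion of a closed coisotropic submanifold $N$ has a time-1-map with at least the cup-length of $N$ many leafwise fixed points. We determine the closed symplectic manifolds in which it suffices to impose the closeness condition on the time-1-map alone. They are those in which, for every loop, the tori of Chern number zero through the loop have a discrete group of areas. In every other closed manifold, and in every positive codimension, there is an $N$ for which even $C^\infty$-closeness does not produce a single leafwise fixed point.

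We also give a negative answer, in every dimension at least four, to Ziltener's question whether a $C^0$-small compactly supported Hamiltonian diffeomorphism is the end point of a $C^0$-small Hamiltonian flow. These counterexamples are open manifolds. Some of them carry Hamiltonian diffeomorphisms that are globally $C^\infty$-small and have no leafwise fixed points. This disproves a conjecture of Atallah, Chass\'e, Leclercq, and Shelukhin.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

Let $(M,\om)$ be a symplectic manifold of dimension $2n$, without boundary, and $N\sub M$ a coisotropic submanifold. The kernel $TN^\om$ of $\om|_N$ is tangent to a foliation of $N$, whose leaves are called isotropic. Given a map $\phi:M\to M$, we write $\Fix(\phi,N)$ for the set of its \emph{leafwise fixed points}, i.e., of those $x\in N$ that lie on the same leaf as $\phi(x)$. For $N=M$ these are the fixed points of $\phi$. For a connected Lagrangian $N$ they are the points of $N\cap\phi^{-1}(N)$.

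Our sign convention is $dH=\om(X_H,\cdot)$. By $\Ham(M,\om)$ we mean the group of time-1-maps of globally defined Hamiltonian flows, and by $\Ham_c(M,\om)$ the subgroup coming from compactly supported Hamiltonians. As in \cite{Zi}, the \emph{cup-length} $\cl(N)$ is the least $m$ such that, over every commutative ring, every product of $m$ cohomology classes of $N$ of positive degree is zero. It is positive if $N\neq\emptyset$.

J.~Moser \cite{Mo} and A.~Banyaga \cite{Ban} found leafwise fixed points on a closed $N$ for maps that are $C^1$-close to the inclusion of $N$ and satisfy an exactness condition. F.~Ziltener \cite[Theorem 1]{Zi} passed from $C^1$ to $C^0$, at the price of a hypothesis on a whole path. He found a $C^0$-neighbourhood $\UU$ of the inclusion $N\to M$ such that $|\Fix(\phi^1,N)|\geq\cl(N)$ for every Hamiltonian flow $(\phi^t)$ satisfying
\begin{equation}\label{eq:path}
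\phi^t|_N\in\UU\quad\textrm{for every }t\in[0,1].
\end{equation}
Smallness in Hofer's norm is not a substitute for this condition, by an example of V.~L.~Ginzburg and B.~Z.~G\"urel \cite{GG}. Since the conclusion involves only $\phi^1$, one is led to the following problem.

\medskip\noindent\textbf{Problem.} \emph{When is it enough to assume (\ref{eq:path}) for $t=1$?}\medskip

The answer is expressed in terms of the following groups. Let $S^1:=\R/\Z$ and let $\gamma:S^1\to M$ be a smooth loop. We define its \emph{period group} to be
\[P(\gamma):=\left\{\int_{S^1\x S^1}u^*\om\;\middle|\;u\in C^\infty(S^1\x S^1,M),\ u(0,\cdot)=\gamma,\ \langle c_1(M),[u]\rangle=0\right\}\sub\R.\]
The notion of $\OO$-nondegeneracy that appears below is the one from \cite{Zi}. It is recalled in Section \ref{sec:periods}.

\begin{thm}[leafwise fixed points and periods]\label{thm:main}
Let $(M,\om)$ be a symplectic manifold of dimension $2n$.
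\begin{enui}
\item\label{main:exist} Let $N\sub M$ be a closed coisotropic submanifold such that $P(\gamma)$ is discrete for every loop $\gamma$ in $N$, and let $\OO$ be a neighbourhood of the diagonal in $N\x N$. Then the inclusion $N\to M$ has a $C^0$-neighbourhood $\UU$ such that every $\phi\in\Ham(M,\om)$ with $\phi|_N\in\UU$ satisfies
\begin{equation}\label{eq:cl}|\Fix(\phi,N)|\geq\cl(N),\end{equation}
and, if $(\phi,N)$ is $\OO$-nondegenerate, also
\begin{equation}\label{eq:betti}|\Fix(\phi,N)|\geq\sum_ib_i(N,\Z_2).\end{equation}
\item\label{main:nonexist} Assume that $n\geq2$ and that for some loop $\gamma$ the group $P(\gamma)$ contains two rationally independent numbers. Then there exist an open set $U\sub M$, closed connected coisotropic submanifolds $N_k\sub U$ of codimension $k=1,\ldots,n$, and a sequence $\phi_j\in\Ham_c(M,\om)$, such that $\phi_j|_U$ converges to the inclusion in $C^\infty$ and
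\[\Fix(\phi_j,N_k)=\emptyset\quad\textrm{for all }j,k.\]
\end{enui}
\end{thm}

If $M$ is closed then $P(\gamma)$ is finitely generated. It is then either discrete or contains two rationally independent numbers. Hence the theorem solves the problem for closed manifolds, in the following sense.

\begin{cor}[dichotomy]\label{cor:dichotomy}
Let $(M,\om)$ be closed, $n\geq2$, and $k\in\{1,\ldots,n\}$. The following are equivalent.
\begin{enumerate}[(a)]
\item\label{a} The group $P(\gamma)$ is discrete for every loop $\gamma$ in $M$.
\item For every closed coisotropic $N\sub M$, inequality (\ref{eq:cl}) holds for all $\phi\in\Ham(M,\om)$ whose restriction to $N$ is sufficiently $C^0$-close to the inclusion.
\item For every nonempty closed coisotropic $N\sub M$ of codimension $k$, we have $\Fix(\phi,N)\neq\emptyset$ for all $\phi\in\Ham(M,\om)$ whose restriction to $N$ is sufficiently $C^\infty$-close to the inclusion.
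\end{enumerate}
\end{cor}

Thus the regularity in which closeness is measured plays no role, and neither does the codimension.

\begin{Rmks}\
\begin{itemize}
\item Condition (\ref{a}) holds if $[\om]$ is a multiple of a rational class, if $\om$ vanishes on tori, or if the kernel of $c_1$ in $H_2(M,\Z)$ has rank at most one. The last case covers every symplectic form on $S^2\x S^2$.
\item It fails for $\R^4/\Z^4$ with the form $dx_1\wedge dy_1+\sqrt2\,dx_2\wedge dy_2$. Here the loop in the direction $\dd_{x_1}+\dd_{x_2}$ has the periods $1$ and $\sqrt2$.
\item It fails for the blow-up of any connected symplectic manifold of dimension at least four at three points with small, rationally independent sizes. Indeed, if $e_1,e_2,e_3$ are lines in the exceptional divisors, then $e_1-e_2$ and $e_1-e_3$ are spherical classes of Chern number zero with rationally independent areas.
\end{itemize}
\end{Rmks}

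Ziltener suggested another way of removing the path from (\ref{eq:path}), for maps that are small on all of $M$. In \cite[Remark 2]{Zi} he asked the following. The group $\Ham_c(M,\om)$ carries the strong $C^0$-topology here.

\medskip\noindent\textbf{Question.} \emph{Given a neighbourhood $\UU$ of the identity in $\Ham_c(M,\om)$, is every element that is sufficiently close to the identity the time-1-map of a compactly supported Hamiltonian whose flow stays in $\UU$?}\medskip

As he pointed out, the answer is yes for $\R^{2n}$ and for closed surfaces, by work of S.~Seyfaddini \cite{Se}, and a positive answer for $M$ implies that all sufficiently $C^0$-small elements of $\Ham_c(M,\om)$ have leafwise fixed points on a given closed $N$. Our second result shows that both the question and this consequence fail from dimension four on.

\begin{thm}[globally small counterexamples]\label{thm:open}
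Let $(X,\om)$ be a connected symplectic manifold of dimension $2n\geq4$. Assume that there are $A,B\in\pi_2(X)$ with $c_1(A)=c_1(B)=0$ whose areas are rationally independent. Let $G:=\om(A)\Z+\om(B)\Z$, which is dense in $\R$.
\begin{enui}
\item\label{open:question} The answer to the Question is no for $X$ with two points removed.
\item\label{open:fix} Removing two small cubes from $X$ and attaching a $1$-handle yields a symplectic manifold $M$ with the following property. There exist a compactly supported symplectic flow $(\chi^t)_{t\in\R}$ on $M$, closed connected coisotropic submanifolds $N_k\sub M$ of codimension $k=1,\ldots,n$, and $t_0>0$, such that
\begin{align*}
\chi^t&\in\Ham_c(M,\om)&&\textrm{for every }t\in G,\\
\Fix(\chi^t,N_k)&=\emptyset&&\textrm{for every $k$ and }0<|t|\leq t_0.
\end{align*}
\end{enui}
\end{thm}

M.~Atallah, J.-P.~Chass\'e, R.~Leclercq, and E.~Shelukhin \cite[Section 1.2.3]{ACLS} conjectured that a closed Lagrangian submanifold of a symplectic manifold cannot be displaced by arbitrarily $C^0$-small Hamiltonian diffeomorphisms. The torus $N_n$ in (\ref{open:fix}) is a counterexample.

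\begin{Rmk}[what is left open]
The manifolds in Theorem \ref{thm:open} are not compact, and the proof depends on this. This article does not decide the Question for closed manifolds. The consequence that Ziltener wanted to draw from it does, however, hold for the following closed manifolds. Recall that a closed connected $M$ is of \emph{Lefschetz type} if $\cup\,[\om]^{n-1}$ is injective on $H^1(M,\R)$. K\"ahler manifolds are examples.
\end{Rmk}

\begin{cor}[globally small maps of closed manifolds]\label{cor:global}
Let $(M,\om)$ be closed and connected. Assume that it satisfies (\ref{a}) or is of Lefschetz type. Let $N$ be a closed coisotropic submanifold and $\OO$ a neighbourhood of the diagonal in $N\x N$. Then every $\phi\in\Ham(M,\om)$ that is sufficiently $C^0$-close to the identity satisfies (\ref{eq:cl}), and also (\ref{eq:betti}) if $(\phi,N)$ is $\OO$-nondegenerate.
\end{cor}

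\begin{Rmk}[earlier work on the Lagrangian case]
The idea of changing the action of a small Lagrangian torus by transporting it around a sphere is due to Yu.~Chekanov and F.~Schlenk \cite{CS}. It underlies both of our constructions.

For Lagrangian $N$, the article \cite{ACLS} proves intersection results under rationality assumptions, including the conjecture above when $\om(\pi_2(M))$ is discrete. It also contains examples in every manifold of dimension at least six in which $\phi(N)$ is close to $N$ and disjoint from it. There only the \emph{images} are close, so there is no conflict with Theorem \ref{thm:main}(\ref{main:exist}). The same article announces work of Atallah and Shelukhin on exactness of the graphs of $C^0$-small Hamiltonian diffeomorphisms of closed manifolds. We do not use that work. The $C^0$-rigidity of the Liouville and Maslov classes, on which Lemma \ref{le:small} below is a variation, was studied by C.~Membrez and E.~Opshtein \cite{MO}; see also \cite[Section 1.2.4]{ACLS}.

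J.~Brendel, J.-P.~Chass\'e, and R.~Leclercq \cite[Section 1.2]{BCL} asked when the flux-monodromy groups of all Lagrangians in $M$ are discrete. They proved that discreteness of $\om(\ker c_1)$ on $\pi_2(M)$ is necessary and on $H_2(M,\Z)$ is sufficient, and they suspected that the second condition is the exact one. For closed $M$ the exact condition turns out to be (\ref{a}), which differs from both. See Corollary \ref{cor:fm}.
\end{Rmk}

The idea of the proof of Theorem \ref{thm:main}(\ref{main:exist}) is to lift the single map $\phi|_N$, rather than a flow, to the symplectic manifold $\wt M$ of \cite{Zi}. The lift is a Lagrangian embedding of $N$ into $T^*N$. Its Liouville class on a loop $\gamma$ is the area of a torus through $\gamma$, and its Maslov class is twice the Chern number of that torus, up to sign. The theory of nearby Lagrangians shows that the first number is small and the second is zero. Discreteness of $P(\gamma)$ then makes the lift exact.

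For part (\ref{main:nonexist}) we carry a thin tube about $\gamma$ around two tori, again and again, following the pattern of an irrational rotation. The main point is that the thickness of the tube does not depend on the number of steps.

\section{Periods of a loop and nondegeneracy}\label{sec:periods}

Tori through $\gamma$ can be concatenated and reversed. They can also be conjugated by a homotopy of $\gamma$. Therefore $P(\gamma)$ is a subgroup of $\om(H_2(M,\Z))$ that depends only on the free homotopy class of $\gamma$. Piecewise smooth tori give the same group. By the \emph{area} of a map $c:[0,1]\x S^1\to M$ or $c:[0,1]^2\to M$ we mean $\int c^*\om$, taken with the product orientation.

We now attach periods to a map that is close to the identity along a closed submanifold $N$. Fix a Riemannian metric on $M$. Let $(\phi^t)$ be a Hamiltonian flow such that $\phi:=\phi^1$ is $C^0$-close to the inclusion on $N$. Joining $x$ to $\phi(x)$ by the short geodesic gives a homotopy
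\[h_s:N\to M,\qquad h_0=\textrm{inclusion},\qquad h_1=\phi|_N.\]
Let $\gamma$ be a loop in $N$ and $c(s,\theta):=h_s(\gamma(\theta))$. We choose a symplectic trivialization of $c^*TM$. It turns $\theta\mapsto d\phi(\gamma(\theta))$ into a loop in $\Sp(2n)$. We define
\[a_\phi(\gamma):=\textrm{area of }c,\qquad m_\phi(\gamma):=\textrm{class of this loop in }\pi_1(\Sp(2n))=\Z.\]
By Stokes' theorem $a_\phi$ is a class in $H^1(N,\R)$.

\begin{lemma}[flux is a period]\label{le:period}
If $m_\phi(\gamma)=0$ then $a_\phi(\gamma)\in P(\gamma)$.
\end{lemma}
\begin{proof}
Let $u$ be the torus obtained by following $c$ and then running backwards through the cylinder $(t,\theta)\mapsto\phi^t(\gamma(\theta))$. The second cylinder has area zero, because the flow is Hamiltonian. Hence $u$ has area $a_\phi(\gamma)$. The maps $d\phi^t$ trivialize $TM$ over the second cylinder. Comparing with the trivialization over $c$, we see that the Chern number of $u$ is $\pm m_\phi(\gamma)$.
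\end{proof}

We recall the nondegeneracy condition of \cite[Section 2]{Zi}. Let $N$ be coisotropic and $\pr:TN\to TN/TN^\om$ the projection. For a path $x:[0,1]\to N$ inside a leaf we denote by $\hol_x$ the linear holonomy of the isotropic foliation. It is characterized by the following property. If $y_s$ is a smooth family of maps from a neighbourhood of $x(0)$ in $N$ to $N$, such that $y_0$ is the inclusion, $y_s(x(0))=x(s)$, and $\dd_sy_s\in TN^\om$, then
\begin{equation}\label{eq:hol}\hol_x\pr w=\pr dy_1w\quad\textrm{for all }w\in T_{x(0)}N.\end{equation}
The pair $(\phi,N)$ is called \emph{$\OO$-nondegenerate} if the following holds for every path $x$ inside a leaf with $x(1)=\phi(x(0))$ and $(x(0),x(s))\in\OO$ for all $s$. The only $w\in T_{x(0)}N$ satisfying
\[d\phi\,w\in T_{x(1)}N,\qquad\hol_x\pr w=\pr d\phi\,w\]
is $w=0$.

\section{Proof of Theorem \ref{thm:main}}

\subsection*{Existence of leafwise fixed points}

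Let $\lambda$ be the tautological $1$-form of a cotangent bundle. We need the following facts. None of them requires $L$ to be Hamiltonian isotopic to the zero section.

\begin{prop}[nearby Lagrangians]\label{prop:nearby}
Let $Q$ be a closed connected manifold and $L\sub T^*Q$ a closed connected exact Lagrangian submanifold.
\begin{enui}
\item\label{near:maslov} The Maslov class of $L$ vanishes.
\item\label{near:selector} If $Q$ is orientable, there is a Lipschitz function $f:Q\to\R$ such that $df(q)\in L$ for almost every $q\in Q$.
\item\label{near:betti} If $L$ is transverse to the zero section $Q$, then $|L\cap Q|\geq\sum_ib_i(Q,\Z_2)$.
\item\label{near:cl} We have $|L\cap Q|\geq\cl(Q)$.
\end{enui}
\end{prop}
\begin{proof}
Statement (\ref{near:maslov}) is due to T.~Kragh and M.~Abouzaid \cite{Kr}; see also \cite[Part 13]{Gu}. Statement (\ref{near:selector}) is \cite[Theorem 1.2]{AOS}. For (\ref{near:betti}) in this generality see \cite{Ike}. Statement (\ref{near:cl}) is deduced from \cite{Gu} in the appendix.
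\end{proof}

Let $N\sub M$ be a closed connected coisotropic submanifold of codimension $k$, and $D:=TN^\om$. By \cite[Lemma 4]{Zi} there is a symplectic submanifold $\wt M$ of $\big(M\x M,\om\oplus(-\om)\big)$ that lies in $M\x N$ and contains $\wt N:=\{(x,x)\,|\,x\in N\}$ as a Lagrangian submanifold. After shrinking $\wt M$, we use Weinstein's theorem to identify it with a neighbourhood of the zero section in $(T^*N,d\lambda)$, in such a way that $(x,x)$ becomes $0_x$.

We choose a metric on $N$ and denote by $e:D\to N$ the exponential map of the leaves. Thus $s\mapsto e(x,sv)$ is a path in the leaf through $x$ with initial velocity $v$.

\begin{lemma}[lifting map]\label{le:lift}
There exist an open neighbourhood $W\sub N\x M$ of $\{(x,x)\,|\,x\in N\}$ and a smooth map $W\ni(x,z)\mapsto v(x,z)\in D_x$ with $v(x,x)=0$, such that
\[\Lambda(x,z):=\big(z,\,e(x,v(x,z))\big)\]
lies in $\wt M$. The map $\Lambda:W\to T^*N$ satisfies
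\begin{equation}\label{eq:Lambda}\Lambda^*d\lambda=\pr_M^*\om-\pr_N^*(\om|_N).\end{equation}
\end{lemma}
\begin{proof}
The space $\{0\}\x D_x$ is symplectically orthogonal to $T_{(x,x)}(M\x N)$. Since $\wt M$ is symplectic, it meets $T_{(x,x)}\wt M$ only in zero. Since $\dim\wt M+k=4n-k=\dim(M\x N)$, it is a complement of $T_{(x,x)}\wt M$ in $T_{(x,x)}(M\x N)$. Hence the implicit function theorem provides $W$ and $v$.

Consider the maps $y_s(x,z):=e(x,sv(x,z))$ from $W$ to $N$. We have $y_0=\pr_N$, and $\dd_sy_s$ lies in the kernel of the closed form $\om|_N$. By Cartan's formula $y_1^*(\om|_N)=\pr_N^*(\om|_N)$. This proves (\ref{eq:Lambda}).
\end{proof}

Let $\phi\in\Ham(M,\om)$ be so close to the inclusion on $N$ that $(x,h_s(x))\in W$ for all $x$ and $s$. We define
\[j_s(x):=\Lambda(x,h_s(x)),\qquad j:=j_1:N\to T^*N.\]
The first component of $j$ in $M\x N$ is the embedding $\phi|_N$. Together with (\ref{eq:Lambda}) this shows that $j$ is a Lagrangian embedding. The map $j_0$ is the zero section, and $j$ is arbitrarily $C^0$-close to it if $\phi|_N$ is sufficiently $C^0$-close to the inclusion.

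\begin{lemma}[Liouville and Maslov classes of the lift]\label{le:classes}
For every loop $\gamma$ in $N$ we have $\int_\gamma j^*\lambda=a_\phi(\gamma)$, and the Maslov class of $j$ takes the value $\pm2m_\phi(\gamma)$ on $\gamma$.
\end{lemma}
\begin{proof}
We integrate (\ref{eq:Lambda}) over the cylinder $(s,\theta)\mapsto\big(\gamma(\theta),h_s(\gamma(\theta))\big)$. The second term on the right contributes zero, because the first component does not depend on $s$. The first assertion follows from Stokes' theorem.

For the second assertion we consider over $W$ the symplectic vector bundle and the coisotropic subbundle
\[E_{(x,z)}:=\big(T_zM\oplus T_xM,\,\om\oplus(-\om)\big),\qquad C_{(x,z)}:=T_zM\oplus T_xN.\]
We have $C=TW$, and the symplectic complement of $C$ is $K:=\{0\}\oplus D$. By (\ref{eq:Lambda}) and a dimension count, $d\Lambda$ induces a symplectic isomorphism $C/K\to\Lambda^*T(T^*N)$. For a symplectic isomorphism $A:T_xM\to T_zM$, the graph $\ell(A):=\{(Aw,w)\}$ is a Lagrangian subspace of $E_{(x,z)}$ that meets $K$ only in zero. We write $\ell(A)_\red:=d\Lambda(\ell(A)\cap C)$. Then
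\[\ell(d\phi(x))_\red=dj(T_xN).\]

Let $A_{s,\theta}:T_{\gamma(\theta)}M\to T_{h_s(\gamma(\theta))}M$ be the isomorphisms given by the trivialization that was used to define $m_\phi(\gamma)$. The spaces $\ell(A_{s,\theta})_\red$ form a Lagrangian subbundle along the cylinder $j_s(\gamma(\theta))$. At $s=0$ they are tangent to the zero section. Hence the loop $\ell(A_{1,\theta})_\red$ has Maslov index zero relative to the cotangent fibres. It follows that the Maslov class of $j$ on $\gamma$ is the index of the loop $\ell(d\phi)_\red$ relative to $\ell(A_1)_\red$. By Lemma \ref{le:reduction} this is the index of $\ell(d\phi)$ relative to $\ell(A_1)$. The graph of a loop in $\Sp(2n)$ of class $m$ has index $\pm2m$ relative to the diagonal. This proves the lemma.
\end{proof}

\begin{lemma}[index zero and small flux]\label{le:small}
For every loop $\gamma$ in $N$ we have
\[m_\phi(\gamma)=0,\qquad|a_\phi(\gamma)|\leq\eps\cdot\operatorname{length}(\gamma),\qquad\textrm{where }\eps:=\max_{x\in N}|j(x)|.\]
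\end{lemma}
\begin{proof}
Let $\pi:T^*N\to N$ be the projection and $\alpha$ a closed $1$-form on $N$ in the class of $j^*\lambda$. Since $\pi\circ j$ is homotopic to the identity, the form $j^*\lambda-(\pi\circ j)^*\alpha$ is exact. Hence the fibrewise translate $L:=j(N)-\alpha$ is a closed connected exact Lagrangian. Translation preserves the cotangent fibres, and therefore the Maslov class. Thus $m_\phi(\gamma)=0$ by Proposition \ref{prop:nearby}(\ref{near:maslov}) and Lemma \ref{le:classes}.

For the estimate we may assume that $N$ is orientable. Otherwise we pull $L$ and $\alpha$ back to the orientation cover and replace $\gamma$ by its double. Let $f$ be as in Proposition \ref{prop:nearby}(\ref{near:selector}). Almost everywhere $\alpha+df$ lies in $j(N)$, and so it has norm at most $\eps$. On the universal cover of $N$, the sum of $f$ and a primitive of $\alpha$ is therefore $\eps$-Lipschitz. Hence $|\int_\gamma\alpha|\leq\eps\cdot\operatorname{length}(\gamma)$. By Lemma \ref{le:classes} this integral is $a_\phi(\gamma)$.
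\end{proof}

\begin{lemma}[counting]\label{le:count}
Let $\OO$ be a neighbourhood of the diagonal in $N\x N$. If $\phi|_N$ is sufficiently $C^0$-close to the inclusion and $a_\phi=0$, then (\ref{eq:cl}) holds, and so does (\ref{eq:betti}) if $(\phi,N)$ is $\OO$-nondegenerate.
\end{lemma}
\begin{proof}
By Lemma \ref{le:classes} the Lagrangian $j(N)$ is exact. We write
\[y_s(x):=e\big(x,s\,v(x,\phi(x))\big),\qquad\textrm{so that}\qquad j=(\phi|_N,y_1).\]
If $j(x)\in\wt N$ then $\phi(x)=y_1(x)$, which lies on the leaf through $x$. Hence $j^{-1}(\wt N)\sub\Fix(\phi,N)$, and (\ref{eq:cl}) follows from Proposition \ref{prop:nearby}(\ref{near:cl}).

If $\phi|_N$ is close enough to the inclusion then $(x,y_s(x))\in\OO$ for all $x$ and $s$. Assume that $(\phi,N)$ is $\OO$-nondegenerate. Let $x\in j^{-1}(\wt N)$ and $w\in T_xN$ be such that $dj\,w$ is tangent to $\wt N$. Then $d\phi\,w=dy_1w\in TN$. By (\ref{eq:hol}) the holonomy along $s\mapsto y_s(x)$ takes $\pr w$ to $\pr dy_1w=\pr d\phi\,w$. Hence $w=0$. Thus $j(N)$ is transverse to the zero section, and (\ref{eq:betti}) follows from Proposition \ref{prop:nearby}(\ref{near:betti}).
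\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(\ref{main:exist})]
We may treat the components of $N$ separately, and so assume that $N$ is connected. We choose loops $\gamma_1,\ldots,\gamma_b$ that span $H_1(N,\R)$. By Lemmas \ref{le:small} and \ref{le:period} we have $a_\phi(\gamma_i)\in P(\gamma_i)$, and these numbers are arbitrarily small if $\phi|_N$ is sufficiently $C^0$-close to the inclusion. Since the groups $P(\gamma_i)$ are discrete, there is a neighbourhood $\UU$ such that $\phi|_N\in\UU$ implies $a_\phi=0$. Now we apply Lemma \ref{le:count}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
If (\ref{a}) holds, this is a special case of Theorem \ref{thm:main}(\ref{main:exist}). Assume that $M$ is of Lefschetz type. By Lemma \ref{le:small}, applied to the coisotropic submanifold $M$, the class $a_\phi\in H^1(M,\R)$ tends to zero as $\phi\to\id$.

We now use an argument from \cite{LMP}. Following $(h_s)$ and then going back along $(\phi^t)$ gives a map $u:S^1\x M\to M$ with $u^*[\om]=[\om]+[ds]\cup a_\phi$. Hence
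\[u^*[\om]^n=[\om]^n+n\,[ds]\cup a_\phi\cup[\om]^{n-1}.\]
The class $[\om]^n$ is $\int_M\om^n$ times an integral class. Therefore $a_\phi\cup[\om]^{n-1}$ lies in a fixed lattice in $H^{2n-1}(M,\R)$. For $\phi$ close to the identity it vanishes, and then $a_\phi=0$. Restricting to the components of $N$, we conclude by Lemma \ref{le:count}.
\end{proof}

\subsection*{Absence of leafwise fixed points}

Let $n\geq2$. We work with the model
\[Z:=S^1\x\R\x\C^{n-1}\ni(\theta,p,z),\qquad\Om:=dp\wedge d\theta+\om_0,\]
where $\om_0=d\lambda_0$ and $\lambda_0=\sum_ix_i\,dy_i$. We define
\[S:=S^1\x\{0\}\x\{0\},\qquad V_\rho:=\{p^2+|z|^2\leq\rho^2\},\qquad\tau_t(\theta,p,z):=(\theta,p+t,z).\]
A \emph{tube} is a symplectic embedding $\iota$ of a neighbourhood of $S$ into $M$, and $\iota|_S$ is its \emph{core}. By the isotropic neighbourhood theorem every embedded loop in $M$ is the core of a tube.

\begin{lemma}[model submanifolds]\label{le:N}
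For every $\rho>0$ and $k\in\{1,\ldots,n\}$ the interior of $V_\rho$ contains a closed connected coisotropic submanifold $N_k^0$ of codimension $k$ such that $\Fix(\tau_t,N_k^0)=\emptyset$ for every $t\neq0$.
\end{lemma}
\begin{proof}
Let $0<\eps<\rho/\sqrt n$. For $k<n$ we define $N_k^0$ by the equations
\[p^2+|z_1|^2+\cdots+|z_{n-k}|^2=\eps^2,\qquad|z_i|^2=\eps^2\quad\textrm{for }n-k<i\leq n-1.\]
For $k=n$ we use the equations $p=0$ and $|z_i|^2=\eps^2$ for all $i$. In each case this is a connected regular level set of $k$ functions that Poisson commute with each other and with $p$. Hence it is coisotropic and $p$ is constant on its leaves. The map $\tau_t$ changes $p$ by $t$.
\end{proof}

The \emph{flux} of a path of tubes is the area of the cylinder swept out by the cores. For tubes $\iota,\iota'$ defined near $V_\rho$ we write
\[\iota\sim_\rho\iota'\quad:\Longleftrightarrow\quad\textrm{there exists }\phi\in\Ham_c(M,\om)\textrm{ with }\phi\circ\iota=\iota'\textrm{ on }V_\rho.\]
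This is an equivalence relation. Suppose that $(\iota_s)_{s\in[0,1]}$ is a path of tubes defined near $V_\rho$, all of whose initial segments have flux zero. Since $S$ generates $H_1(V_\rho)$, the path is generated by Hamiltonians defined near $\iota_s(V_\rho)$. Cutting these off, we obtain $\iota_0\sim_\rho\iota_1$. We call such a path \emph{exact}.

Flux will be corrected by means of the next lemma. The \emph{action} of a loop in $Z$ is the integral of $p\,d\theta+\lambda_0$ over it.

\begin{lemma}[spirals]\label{le:spiral}
Let $\eta,A>0$. There is a smooth family of symplectomorphisms $\sigma_{b,a}$ of $Z$, for $b\in[0,1]$ and $a\in[-A,A]$, such that $\sigma_{0,0}=\id$, $\sigma_{b,a}(S)\sub V_{\eta/2}$, and the loop $\sigma_{b,a}\circ\tau_t|_S$ has action $ab+t$.
\end{lemma}
\begin{proof}
For a loop $w:S^1\to\C^{n-1}$ we consider the diffeomorphism
\[(\theta,p,z)\mapsto\big(\theta,\;p-\om_0(z,\dot w(\theta)),\;z+w(\theta)\big).\]
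The pullback of $\om_0$ is $\om_0+\om_0(dz,\dot w)\wedge d\theta$, and that of $dp\wedge d\theta$ is $dp\wedge d\theta-\om_0(dz,\dot w)\wedge d\theta$. So the map is symplectic. It takes $(\theta,t,0)$ to $(\theta,t,w(\theta))$. We let $\sigma_{b,a}$ be the map associated with the loop
\[w(\theta):=\frac{b\eta}4\cos(2\pi K\theta)+\frac{4ai}{\pi K\eta}\sin(2\pi K\theta)\]
in the first coordinate line. Here $K$ is an integer so large that $|w|\leq\eta/2$ for all $a,b$. We have $\int w^*\lambda_0=ab$, as required.
\end{proof}

The following is a special case of Gromov's $h$-principle for subcritical isotropic embeddings, see \cite{EM}. We include a proof.

\begin{lemma}[equivalence of germs]\label{le:germ}
Let $\iota,\iota'$ be tubes. Assume that their cores are joined by a cylinder $c$ of area zero, and that $c^*TM$ has a symplectic trivialization that restricts to $d\iota$ and $d\iota'$ at the two ends. Then $\iota\sim_\rho\iota'$ for some $\rho>0$.
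\end{lemma}
\begin{proof}
\setcounter{claim}{0}
\begin{claim}\label{claim:path}
For some $\eta>0$ there is a path of tubes from $\iota$ to $\iota'$, defined near $V_\eta$, with flux zero.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:path}]
Since $\dim M\geq4$, we may perturb $c$ relative to its ends so that every $c_s:=c(s,\cdot)$ is embedded. This affects neither the area nor the existence of the trivialization. The section $\om(\dd_sc_s,\cdot)$ of $T^*M$ along $c_s$ extends to a closed $1$-form near $c_s$, smoothly in $s$, because every $1$-form on a circle is closed. Integrating the dual vector fields, we obtain tubes $\iota_s$ with cores $c_s$ and $\iota_0=\iota$. This path has flux zero.

The germ $g:=(\iota')^{-1}\circ\iota_1$ fixes $S$ pointwise. It remains to join $g$ to the identity through symplectic germs with this property. Comparing $d\iota_s$ with the given trivialization, we see that the loop $dg|_S$ is contractible in $\Sp(2n)$. It takes values in the stabilizer of the vector $\dd_\theta$. The quotient of $\Sp(2n)$ by this stabilizer is $\R^{2n}\wo\{0\}$, which is $2$-connected. Hence there is a homotopy $B_r(\theta)$ in the stabilizer from $dg|_S$ to the identity.

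For $\xi=(p,z)$ we set $g_r(\theta,\xi):=(\theta,0)+B_r(\theta)(0,\xi)$. These are germs of diffeomorphisms that fix $S$, with derivative $B_r$ along $S$, and $g_1=\id$. The germs $g$ and $g_0$ have the same $1$-jet along $S$, so linear interpolation joins them through such germs. We have obtained a path from $g$ to $\id$ of germs that fix $S$ and preserve $\Om$ at the points of $S$. Moser's argument with parameters, relative to $S$, corrects it to a path of symplectic germs with the same end points.
\end{proof}

We denote the path from the claim by $(\iota_s)$, and the flux of its restriction to $[0,s]$ by $a(s)$. Then $a(0)=a(1)=0$. We apply Lemma \ref{le:spiral} with $A>\max|a|$ and concatenate the three paths
\[b\mapsto\iota\circ\sigma_{b,0},\qquad s\mapsto\iota_s\circ\sigma_{1,-a(s)},\qquad b\mapsto\iota'\circ\sigma_{1-b,0}.\]
By compactness they are all defined near $V_\rho$ for some $\rho>0$. The first and third are exact, because the cores have action zero in the model. By Stokes' theorem the second has flux $a(s)-a(s)=0$ on $[0,s]$. Hence $\iota\sim_\rho\iota'$.
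\end{proof}

\begin{prop}[small Hamiltonian shifts]\label{prop:shift}
Assume that $P(\gamma)$ contains rationally independent numbers $\alpha,\beta$. Then there exist a tube $\iota$ defined near $V_{2\rho}$, for some $\rho>0$, and a sequence $t_j\in(0,\rho]$ converging to zero, such that
\[\iota\sim_\rho\iota\circ\tau_{t_j}\quad\textrm{for every }j.\]
\end{prop}
\begin{proof}
\setcounter{claim}{0}
We may assume that $\alpha,\beta>0$ and that $\gamma$ is the core of a tube $\kappa$, defined near $V_\eta$. We apply Lemma \ref{le:spiral} with $A:=2(\alpha+\beta)+1$. We choose $r\in(0,1)$ such that $\sigma_{b,a}(V_r)\sub V_\eta$ for all $a,b$, and we define
\[\iota_a:=\kappa\circ\sigma_{1,a}.\]
For $|t|\leq r/2$ and $a,a+t\in[-A,A]$, the path $s\mapsto\iota_{a+st}\circ\tau_{(1-s)t}$ is exact, because its cores have the constant action $a+t$ in the model. Hence
\begin{equation}\label{eq:slide}\iota_a\circ\tau_t\sim_{r/2}\iota_{a+t}.\end{equation}

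\begin{claim}\label{claim:uniform}
There exists $\rho\in(0,r/2]$ such that $\iota_a\sim_\rho\iota_{a+\delta}$ for all $a\in[0,\alpha+\beta]$ and $\delta\in\{\alpha,-\beta\}$.
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:uniform}]
We first fix $a$ and $\delta$. Let $u$ be a torus through $\gamma$ with Chern number zero and area $-\delta$. We join the cores of $\iota_a$ and $\iota_{a+\delta}$ by a cylinder made of three pieces. The first comes from a path of tubes of the form $\kappa\circ\sigma_{b',a'}$ that leads from $\iota_a$ to $\kappa$. The second is $u$, cut open along $\gamma$. The third comes from a path of the same form from $\kappa$ to $\iota_{a+\delta}$. The total area is $-a-\delta+(a+\delta)=0$.

The derivatives of the tubes trivialize $TM$ over the first and third piece. The bundle $u^*TM$ is trivial. Multiplying a trivialization of it by a loop in $\Sp(2n)$ that depends only on $\theta$, we may assume that it equals $d\kappa$ along $\gamma$. The three trivializations then fit together. By Lemma \ref{le:germ} we have $\iota_a\sim_{\rho'}\iota_{a+\delta}$ for some $\rho'\in(0,r]$, which may depend on $a$ and $\delta$.

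Let $|t|\leq\rho'/2$. Then $\tau_t(V_{\rho'/2})\sub V_{\rho'}$. Using (\ref{eq:slide}) twice, we obtain
\[\iota_{a+t}\sim_{\rho'/2}\iota_a\circ\tau_t\sim_{\rho'/2}\iota_{a+\delta}\circ\tau_t\sim_{\rho'/2}\iota_{a+t+\delta}.\]
Thus the radius $\rho'/2$ works for all parameters near $a$. The claim follows from compactness of $[0,\alpha+\beta]$.
\end{proof}

We define $T:[0,\alpha+\beta)\to[0,\alpha+\beta)$ by $T(a):=a+\alpha$ for $a<\beta$ and $T(a):=a-\beta$ otherwise. This is the rotation by $\alpha$ of the circle $\R/(\alpha+\beta)\Z$, which is irrational. Hence the orbit of $0$ contains a sequence $t_j\in(0,\rho]$ that converges to zero. Applying Claim \ref{claim:uniform} repeatedly and then (\ref{eq:slide}), we get
\[\iota_0\sim_\rho\iota_{t_j}\sim_\rho\iota_0\circ\tau_{t_j}.\]
So $\iota:=\iota_0$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(\ref{main:nonexist})]
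We choose $\iota,\rho,t_j$ as in Proposition \ref{prop:shift}, and $\phi_j\in\Ham_c(M,\om)$ such that $\phi_j\circ\iota=\iota\circ\tau_{t_j}$ on $V_\rho$. Let $U$ be the interior of $\iota(V_\rho)$ and $N_k:=\iota(N_k^0)$, with $N_k^0$ as in Lemma \ref{le:N}. Then $\phi_j|_U$ converges to the inclusion in $C^\infty$. Since $\iota$ is injective on $V_{2\rho}$, it identifies $\Fix(\tau_{t_j},N_k^0)=\emptyset$ with $\Fix(\phi_j,N_k)$.
\end{proof}

The same proposition settles the problem from \cite{BCL} that was mentioned in the introduction. Let $L\sub M$ be a closed connected Lagrangian. A loop of Lagrangians based at $L$ has a flux in $H^1(L,\R)$, given by the areas of the cylinders swept out by loops in $L$. It also has a monodromy in the discrete group $\pi_0(\operatorname{Diff}L)$. These pairs form the \emph{flux-monodromy group} $\Gamma(L)\sub H^1(L,\R)\rtimes\pi_0(\operatorname{Diff}L)$.

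\begin{cor}[flux-monodromy groups]\label{cor:fm}
Let $(M,\om)$ be closed and $n\geq2$. Then $\Gamma(L)$ is discrete for every closed connected Lagrangian $L\sub M$ if and only if (\ref{a}) holds.
\end{cor}
\begin{proof}
The group $\Gamma(L)$ is discrete if and only if $0$ is isolated among the fluxes of loops with trivial monodromy. Such a loop lifts to a loop of embeddings of $L$, under which each loop $\gamma$ in $L$ sweeps out a torus. Over this torus $TM$ has a Lagrangian subbundle, so the Chern number is zero. Hence the flux on $\gamma$ lies in $P(\gamma)$, and (\ref{a}) implies discreteness.

If (\ref{a}) fails, we take $L:=N_n$ and $\phi_j$ as in the previous proof. We move $L$ by a Hamiltonian flow that ends at $\phi_j$ and return along $s\mapsto\iota\circ\tau_{(1-s)t_j}$. This loop has trivial monodromy and flux $-t_j[d\theta]\neq0$, which converges to zero.
\end{proof}

\begin{Rmk}
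Consider the product of three surfaces of genus two, with areas $1,\sqrt2,\sqrt3$. Every torus in it has area zero, so (\ref{a}) holds, although $\om$ takes a dense set of values on the kernel of $c_1$ in $H_2$. On the other hand, the four-torus from the introduction violates (\ref{a}) and has $\pi_2=0$. Hence neither of the two conditions in \cite{BCL} is equivalent to (\ref{a}).
\end{Rmk}

\section{Proof of Theorem \ref{thm:open}}

We fix distinct points $x_0,x_1\in X$ and a compactly supported function $h:X\to\R$ that equals $0$ near $x_0$ and $1$ near $x_1$. Its Hamiltonian flow $(\psi^t)$ is the identity near both points. We also fix a path $\delta:[0,1]\to X$ from $x_0$ to $x_1$. If a Hamiltonian flow $(\phi_H^t)$ fixes $x_0$ and $x_1$, then the square $(t,r)\mapsto\phi_H^t(\delta(r))$ has area
\begin{equation}\label{eq:area}\int_0^1\big(H_t(x_1)-H_t(x_0)\big)\,dt.\end{equation}
The idea is to cancel the value of $h$ at $x_1$ by pushing $x_1$ around a sphere, while $x_0$ stays at rest.

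\begin{lemma}[pushing a point around a sphere]\label{le:push}
If $A\in\pi_2(X)$ and $c_1(A)=0$, then $\psi^{\om(A)}$ is the time-1-map of a Hamiltonian with compact support in $[0,1]\x\big(X\wo\{x_0,x_1\}\big)$.
\end{lemma}
\begin{proof}
Since $\dim X\geq4$, we can represent $A$ by a smooth map $f:[0,1]^2\to X\wo\{x_0\}$ that equals $x_1$ near the boundary. Since $c_1(A)=0$, the bundle $f^*TX$ has a symplectic frame that is constant near the boundary. Darboux's theorem with parameters yields symplectic embeddings $\kappa_{s,t}$ of a small ball into $X\wo\{x_0\}$, centred at $f(s,t)$, that agree with a fixed embedding $\kappa$ for $(s,t)$ near the boundary.

For fixed $t$, the path $s\mapsto\kappa_{s,t}$ is generated by Hamiltonians on the moving ball. We normalize them to vanish at the centre and cut them off near the boundary of the ball. This gives a smooth family of functions $F_{s,t}$, supported in a fixed compact subset of $X\wo\{x_0\}$. Let $\Phi_{s,t}$ be their flow in the variable $s$. Then $\Phi_{s,t}\circ\kappa=\kappa_{s,t}$ on a smaller ball, and $\Phi_{s,t}=\id$ if $s=0$ or $t\in\{0,1\}$.

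Therefore $t\mapsto\Phi_{1,t}$ is a loop of maps that are the identity on fixed neighbourhoods of $x_0$ and $x_1$. It is the flow of the Hamiltonian $H$ given by
\[H_t\circ\Phi_{1,t}=\int_0^1(\dd_tF_{s,t})\circ\Phi_{s,t}\,ds.\]
The function $H_t$ has compact support, vanishes near $x_0$, and equals a constant $c(t)$ near $x_1$.

We apply Stokes' theorem to the cube $(s,t,r)\mapsto\Phi_{s,t}(\delta(r))$. The faces $s=0$, $t=0$, $t=1$, and $r=0$ have area zero. The face $r=1$ is the map $f$. By (\ref{eq:area}) the face $s=1$ has area $\int_0^1c(t)\,dt$. Hence this integral is $\pm\om(A)$. Reversing the loop if necessary, we may assume that it is $-\om(A)$.

Let $C(t):=-\int_0^tc$. The path $\psi^{C(t)}\circ\Phi_{1,t}$ leads from the identity to $\psi^{\om(A)}$. It is generated by
\[-c(t)\,h+H_t\circ\psi^{-C(t)},\]
which has compact support and vanishes near $x_0$ and near $x_1$.
\end{proof}

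We apply the lemma to $A$ and to $B$. It follows that there are disjoint closed neighbourhoods $U_0$ of $x_0$ and $U_1$ of $x_1$, near which $h$ is constant, such that
\begin{equation}\label{eq:Ham}\psi^t\in\Ham_c\big(X\wo(U_0\cup U_1),\om\big)\quad\textrm{for every }t\in G.\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:open}(\ref{open:question})]
Let $X':=X\wo\{x_0,x_1\}$. We choose a complete Riemannian metric on $X$ and a positive continuous function $\eps$ on $X$ that is smaller than the injectivity radius at every point. The set
\[\UU:=\big\{\phi\in\Ham_c(X',\om)\,\big|\,d(x,\phi(x))<\eps(x)\textrm{ for all }x\in X'\big\}\]
is a neighbourhood of the identity in the strong $C^0$-topology. The maps $\psi^t$ are supported in a fixed compact subset of $X'$. Hence they converge to the identity in that topology as $t\to0$, and for $t\in G$ they lie in $\Ham_c(X',\om)$ by (\ref{eq:Ham}).

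Let $t\in G\wo\{0\}$ be so small that $d(x,\psi^{st}(x))<\eps(x)$ for all $x\in X$ and $s\in[0,1]$. Suppose that $\psi^t=\phi_H^1$, where $H$ has compact support in $[0,1]\x X'$ and $\phi_H^s\in\UU$ for every $s$. The two squares
\[(s,r)\mapsto\phi_H^s(\delta(r)),\qquad(s,r)\mapsto\psi^{st}(\delta(r))\]
in $X$ agree on the boundary. Both lie in the geodesic ball of radius $\eps(\delta(r))$ about $\delta(r)$. Linear interpolation in normal coordinates at $\delta(r)$ is therefore a homotopy between them relative to the boundary. So they have the same area. By (\ref{eq:area}) these areas are $0$ and $t$, a contradiction. Since $G$ is dense, such maps $\psi^t$ occur in every neighbourhood of the identity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}(\ref{open:fix})]
For small $\eps>0$ and $i=0,1$ we choose a Darboux chart in $U_i$ whose range contains $(-2\eps,2\eps)^{2n}$. We denote the coordinates by $q=(q_1,\ldots,q_{2n})$. Let $C_i\sub U_i$ be the closed cube given by $[-\eps,\eps]^{2n}$, and let
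\[Q:=(-2\eps,2\eps)\x(-\eps/2,\eps/2)^{2n-1}.\]
We define $M$ by gluing $Q$ to $X\wo(C_0\cup C_1)$. The part $\{q_1<-\eps\}$ of $Q$ is identified with the same subset of the chart in $U_0$. The part $\{q_1>\eps\}$ is identified with the same subset of the chart in $U_1$. Since the closed cubes have been removed, the gluing map has a closed graph. Hence $M$ is Hausdorff. It is a symplectic manifold, and we again denote its form by $\om$.

The form $dh$ extends by zero to a closed $1$-form $\beta_0$ on $M$ with compact support. The dual vector field has as its flow the extension of $\psi^t$ by the identity, which we also denote by $\psi^t$. By (\ref{eq:Ham}) we have $\psi^t\in\Ham_c(M,\om)$ for $t\in G$.

Let $\gamma$ be an embedded loop in $M$ that runs from $U_0$ to $U_1$ inside $X\wo(C_0\cup C_1)$ and returns through $Q$. Then $\int_\gamma\beta_0=1$. Let $\iota$ be a tube with core $\gamma$, defined near $V_{3\rho}$. The form $\iota^*\beta_0-d\theta$ is exact on $V_{3\rho}$. Cutting off a primitive of it, we find a compactly supported function $g$ on $M$ such that
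\[\beta:=\beta_0+dg\quad\textrm{satisfies}\quad\iota^*\beta=d\theta\textrm{ on }V_{2\rho}.\]
Let $(\chi^t)$ be the flow of the vector field $Y$ defined by $\om(Y,\cdot)=\beta$. It is symplectic and has compact support. Since $\Om(\dd_p,\cdot)=d\theta$, we have
\[\chi^t\circ\iota=\iota\circ\tau_t\quad\textrm{on }V_\rho,\quad\textrm{for }|t|\leq t_0:=\rho.\]
By Lemma \ref{le:N} the submanifolds $N_k:=\iota(N_k^0)$ satisfy $\Fix(\chi^t,N_k)=\emptyset$ for $0<|t|\leq t_0$.

It remains to show that $\chi^t$ is Hamiltonian for $t\in G$. The flow $\chi^t$ preserves $\beta$, and $\psi^t$ preserves $\beta_0$. Hence the path $\chi^t\circ\psi^{-t}$ is generated by the $1$-form
\[\beta-(\chi^t)_*\beta_0=(\chi^t)_*(\beta-\beta_0)=d\big(g\circ\chi^{-t}\big).\]
So $\chi^t\circ\psi^{-t}\in\Ham_c(M,\om)$ for every $t$. For $t\in G$ it follows that $\chi^t\in\Ham_c(M,\om)$.
\end{proof}

\begin{Rmk}[the role of compactness]
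The form $\beta$ is not exact, and $\chi^t$ is Hamiltonian for arbitrarily small $t\neq0$. On a closed manifold this is ruled out by K.~Ono's proof of the flux conjecture \cite{Ono}. Hence Theorem \ref{thm:open}(\ref{open:fix}) has no closed analogue. This is consistent with Theorem \ref{thm:main}(\ref{main:nonexist}), where the maps are small only near $N_k$.
\end{Rmk}

\appendix
\section{Auxiliary results}

The first lemma was used in the proof of Lemma \ref{le:classes}. Given two Lagrangian subbundles of a symplectic vector bundle over $S^1$, their \emph{relative Maslov index} is the difference of their Maslov indices in any trivialization.

\begin{lemma}[Maslov index and reduction]\label{le:reduction}
Let $E\to S^1$ be a symplectic vector bundle, $C\sub E$ a coisotropic subbundle, and $K$ its symplectic complement. Let $\ell,\ell'\sub E$ be Lagrangian subbundles that meet $K$ only in zero. Then their relative Maslov index equals that of their reductions $\ell_\red,\ell'_\red\sub C/K$.
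\end{lemma}
\begin{proof}
A compatible complex structure $J$ gives a splitting $E=E'\oplus K\oplus JK$ with $C=E'\oplus K$ and $E'\cong C/K$. For $r\in(0,1]$ the map $g_r:=\id\oplus\,r\id\oplus\,r^{-1}\id$ is symplectic. Since $\ell\cap K=0$, the projection $\ell\cap C\to E'$ is injective, with image $\ell_\red$. Taking symplectic complements gives $\ell+C=E$, so that $\ell$ projects onto $JK$. It follows that $g_r\ell$ converges to $\ell_\red\oplus JK$ as $r\to0$, uniformly on $S^1$. The same holds for $\ell'$. The relative index is homotopy invariant and additive under direct sums, which proves the lemma.
\end{proof}

Finally, we prove the cup-length estimate for exact Lagrangians. This is the usual Lusternik--Schnirelmann argument, written for sheaves. Arguments of this kind appear in \cite{AI}.

\begin{proof}[Proof of Proposition \ref{prop:nearby}(\ref{near:cl})]
We may assume that $L\cap Q$ is finite. Let $f:L\to\R$ be a primitive of $\lambda|_L$. We use the following theorem of S.~Guillermou \cite[Parts 12 and 13]{Gu}. There is an object $F$ of the derived category of sheaves of abelian groups on $Q\x\R$ that is zero for $t\ll0$, is the constant sheaf $\Z$ for $t\gg0$, and whose microsupport outside the zero section is
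\[\big\{\big(q,-f(q,\xi);\,\tau\xi,\tau\big)\,\big|\,(q,\xi)\in L,\ \tau>0\big\}.\]
Let $R$ be a commutative ring. We replace $F$ by its derived tensor product with $R$. This does not enlarge the microsupport \cite[Proposition 5.4.14]{KS}.

We call the numbers $-f(q,0)$, for $q\in L\cap Q$, \emph{critical values}. The groups
\[V_t:=H^*\big(Q\x\{t\},F\big)\]
are modules over $H^*(Q,R)$. We have $V_t=0$ for $t\ll0$ and $V_t=H^*(Q,R)$ for $t\gg0$. By the microlocal Morse lemma \cite[Corollary 5.4.19]{KS} they are locally constant away from the critical values.

Let $c$ be a critical value, and let $a<c<b$ be such that there is no other critical value in $[a,b]$. Since the microsupport lies in $\{\tau\geq0\}$, we have $V_c\cong V_b$. The triangle for sections with support in $\{t\geq c\}$ therefore gives an exact sequence of $H^*(Q,R)$-modules
\[H^*(Q,G_c)\to V_b\to V_a,\qquad G_c:=\big(\mathrm{R}\Gamma_{\{t\geq c\}}F\big)\big|_{t=c}.\]
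By the definition of the microsupport, $G_c$ is supported in the finite set $L\cap Q$. Hence classes of positive degree act as zero on $H^*(Q,G_c)$. Consequently, if an element of $V_b$ maps to zero in $V_a$, then it is annihilated by every class of positive degree.

Let $c_1<\cdots<c_m$ be the critical values. We transport $1\in H^0(Q,R)$ down from $t\gg0$ along the maps above. Its image below $c_1$ is zero. By induction on $i$, its image just above $c_i$ is annihilated by every product of $i$ classes of positive degree. For $i=m$ this says that every such product of $m$ classes vanishes in $H^*(Q,R)$. Thus $\cl(Q)\leq m\leq|L\cap Q|$.
\end{proof}

\begin{thebibliography}{ACLS}

\bibitem[AOS]{AOS} L.~Amorim, Y.-G.~Oh, J.~Oliveira dos Santos, \emph{Exact Lagrangian submanifolds, Lagrangian spectral invariants and Aubry--Mather theory}, Math. Proc. Cambridge Philos. Soc. \textbf{165} (2018); arXiv:1603.06966.

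\bibitem[AI]{AI} T.~Asano, Y.~Ike, \emph{Sheaf quantization and intersection of rational Lagrangian immersions}, arXiv:2005.05088.

\bibitem[ACLS]{ACLS} M.~S.~Atallah, J.-P.~Chass\'e, R.~Leclercq, E.~Shelukhin, \emph{Weinstein exactness of nearby Lagrangians and related questions}, arXiv:2410.04158.

\bibitem[Ban]{Ban} A.~Banyaga, \emph{On fixed points of symplectic maps}, Invent. Math. \textbf{56} (1980).

\bibitem[BCL]{BCL} J.~Brendel, J.-P.~Chass\'e, R.~Leclercq, \emph{The Lagrangian flux-monodromy morphism}, arXiv:2607.13900.

\bibitem[CS]{CS} Yu.~Chekanov, F.~Schlenk, \emph{Lagrangian product tori in symplectic manifolds}, Comment. Math. Helv. \textbf{91} (2016).

\bibitem[EM]{EM} Y.~Eliashberg, N.~Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. \textbf{48}, Amer. Math. Soc., 2002.

\bibitem[GG]{GG} V.~L.~Ginzburg, B.~Z.~G\"urel, \emph{Fragility and persistence of leafwise intersections}, Math. Z. \textbf{280} (2015); arXiv:1409.7746.

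\bibitem[Gu]{Gu} S.~Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque \textbf{440} (2023); arXiv:1905.07341.

\bibitem[Ike]{Ike} Y.~Ike, \emph{Compact exact Lagrangian intersections in cotangent bundles via sheaf quantization}, with an appendix by T.~Asano, Publ. Res. Inst. Math. Sci. \textbf{55} (2019); arXiv:1701.02057.

\bibitem[KS]{KS} M.~Kashiwara, P.~Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. \textbf{292}, Springer, 1990.

\bibitem[Kr]{Kr} T.~Kragh, \emph{Parametrized ring-spectra and the nearby Lagrangian conjecture}, with an appendix by M.~Abouzaid, Geom. Topol. \textbf{17} (2013).

\bibitem[LMP]{LMP} F.~Lalonde, D.~McDuff, L.~Polterovich, \emph{On the flux conjectures}, CRM Proc. Lecture Notes \textbf{15}, Amer. Math. Soc., 1998.

\bibitem[MO]{MO} C.~Membrez, E.~Opshtein, \emph{$C^0$-rigidity of Lagrangian submanifolds and punctured holomorphic discs in the cotangent bundle}, Compos. Math. \textbf{157} (2021); arXiv:1712.06404.

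\bibitem[Mo]{Mo} J.~Moser, \emph{A fixed point theorem in symplectic geometry}, Acta Math. \textbf{141} (1978).

\bibitem[Ono]{Ono} K.~Ono, \emph{Floer--Novikov cohomology and the flux conjecture}, Geom. Funct. Anal. \textbf{16} (2006).

\bibitem[Se]{Se} S.~Seyfaddini, \emph{$C^0$-limits of Hamiltonian paths and the Oh--Schwarz spectral invariants}, Int. Math. Res. Not. (2013).

\bibitem[Zi]{Zi} F.~Ziltener, \emph{Leafwise fixed points for $C^0$-small Hamiltonian flows}, arXiv:1408.4578.

\end{thebibliography}

\end{document}
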